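\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ini}{{\rm in}}

\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{defi}{Definition}[section]

\begin{document}

\title[Embedding rational maps in flows]
{Embedding rational maps in flows: the Baker-Szekeres theorem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC-class. Primary: 32H50, 37F80; Secondary: 34C20, 14E07, 37J40}
\maketitle

\section*{Abstract}
Baker and Szekeres proved in 1964 that the infinitesimal generator of a rational function of degree at least two diverges at every fixed point of multiplier $1$. We prove this in every dimension for cohomologically hyperbolic rational maps, with no hypothesis on the unipotent fixed point. More generally, at a fixed point whose eigenvalues have modulus one, the Jordan-Chevalley decomposition of such a map converges only if the map is linearizable. In particular no convergent change of coordinates takes it to a nonlinear Birkhoff normal form at an elliptic point.

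For birational maps of surfaces we obtain a complete answer: the generator converges if and only if the map has a rational first integral.

\section{Introduction}
We study when a rational map is, near a fixed point, the time one map of a holomorphic flow.

Let $\varphi$ be a germ of biholomorphism of $(\C^n,0)$. It has a Jordan-Chevalley decomposition $\varphi=\varphi_s\circ\varphi_u=\varphi_u\circ\varphi_s$ into formal diffeomorphisms, where $\varphi_s$ is formally diagonalizable and $\varphi_u$ has unipotent linear part. There is a unique formal vector field $\log\varphi_u$ with nilpotent linear part whose exponential is $\varphi_u$. It is called the {\it infinitesimal generator}. Rib\'on \cite{Ribon} used this decomposition to reprove a theorem of Zhang \cite{Zhang} and to characterize the formal diffeomorphisms, and the hyperbolic smooth ones, that are embedded in a flow. In those categories the obstructions are resonances. In the holomorphic category one must also decide whether the formal objects converge.

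In dimension one the generator converges exactly when the \'Ecalle-Voronin invariants are trivial \cite{Ecalle,Voronin}. These invariants are hard to compute, but for globally defined maps the answer is simple. By the theorems of Szekeres \cite{Szekeres} and Baker \cite{Baker}, the only rational or entire functions $z+O(z^2)$ with convergent generator are the maps $z/(1+az)$.

Much less is known in higher dimension. The generator of a germ tangent to the identity is Gevrey \cite{BL}, and general unipotent germs can fail to be embeddable even up to formal conjugacy \cite{Ribon2}. Similarly the Birkhoff normalization of a generic symplectic system diverges, see \cite{Siegel,PM,Krikorian}. Such results do not apply to a given map. For given maps, divergence has been proved in particular situations, for instance for some area preserving polynomial maps of the plane by Moser \cite{Moser60} and by Gelfreich and Sauzin \cite{GS}.

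Let $V$ be a smooth complex projective variety of dimension $n\geq1$ and let $\varphi:V\dashrightarrow V$ be a dominant rational map. Its dynamical degrees are
\[ \lambda_i=\lim_{k\to\infty}\deg_i(\varphi^k)^{1/k},\qquad
\deg_i(\varphi)=(\varphi^*H^i\cdot H^{n-i}),\qquad 0\leq i\leq n, \]
where $H$ is any big and nef divisor \cite{DS,Dang}. The map is {\it cohomologically hyperbolic} if one of them is strictly larger than all the others. For $n=1$ this means that the degree is at least $2$. The class contains the non-invertible endomorphisms of $\PP^n$, the regular polynomial automorphisms of $\C^n$ and all surface maps with $\lambda_1\neq\lambda_2$.

By a {\it fixed point} we always mean a point $p=\varphi(p)$ at which $\varphi$ is a local biholomorphism. It is {\it unipotent} if all eigenvalues of $D\varphi(p)$ equal $1$, and {\it indifferent} if they all have modulus $1$.

\begin{teo}
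\label{teo:unip}
The infinitesimal generator of a cohomologically hyperbolic rational map diverges at every unipotent fixed point.
\end{teo}

Equivalently, the germ is not the time one map of a holomorphic vector field with nilpotent linear part. The fixed point can be arbitrarily degenerate and need not be isolated. Theorem \ref{teo:unip} is a special case of the next result, in which no arithmetic condition is imposed on the eigenvalues.

\begin{teo}
\label{teo:indif}
Let $p$ be an indifferent fixed point of a cohomologically hyperbolic rational map $\varphi$. Suppose that $\varphi_s$ is analytically linearizable and that $\log\varphi_u$ converges. Then $\varphi_u=Id$, so $\varphi$ is analytically linearizable at $p$.
\end{teo}

\begin{cor}
\label{cor:birk}
Let $\varphi$ be cohomologically hyperbolic. Suppose that near a fixed point it is analytically conjugated to a Birkhoff normal form
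\[ (x_j,y_j)\mapsto(\nu_je^{\omega_j}x_j,\ \nu_j^{-1}e^{-\omega_j}y_j),\qquad 1\leq j\leq n/2, \]
where $|\nu_j|=1$ and $\omega_j$ is a series in the products $x_iy_i$ with $\omega_j(0)=0$. Then every $\omega_j$ vanishes identically.
\end{cor}

The same holds for maps that depend on parameters.

\begin{teo}
\label{teo:fam}
Let $\pi:V\dashrightarrow B$ be a dominant rational map with $\pi\circ\varphi=\pi$, whose generic fiber is geometrically irreducible and of positive dimension. The conclusions of theorems \ref{teo:unip} and \ref{teo:indif} hold for $\varphi$ if its restriction to the generic fiber is cohomologically hyperbolic.
\end{teo}

For birational maps in dimension two we characterize convergence.

\begin{teo}
\label{teo:surf}
Let $p$ be a unipotent fixed point of a birational map $\varphi$ of a projective surface. Then $\log\varphi$ converges at $p$ if and only if there is a non-constant rational function $g$ with $g\circ\varphi=g$.
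\end{teo}

Thus convergence at one unipotent fixed point implies convergence at all of them.

The proof of theorem \ref{teo:indif} compares two estimates for the Nevanlinna characteristic of $\varphi^k$ on a small polydisc centered at $p$. The iterates of $\varphi$ continue the flow of $\log\varphi_u$ along the positive real times. Since the vector field is nilpotent, the Bernstein-Walsh inequality applies in the time variable. It continues the flow to all complex times, and it shows that the exponential growth rate of the characteristic tends to zero with the size of the polydisc. On the other hand the characteristic behaves like a Weil height. Cohomological hyperbolicity then forces a positive growth rate that does not depend on the polydisc.

The Bernstein-Walsh inequality was applied to divergence problems by P\'erez-Marco \cite{PM} and Rib\'on \cite{Ribon2}, following an idea of Ilyashenko. They use it in an auxiliary parameter, whereas our parameter is the time of a single flow. The lower bound adapts an argument of Matsuzawa and Wang \cite{MW} and of Xie \cite{Xie} for heights of algebraic points. The principle that slow Nevanlinna growth signals integrability goes back to Ablowitz, Halburd and Herbst \cite{AHH}.

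We expect that a convergent generator at a unipotent fixed point always forces $\lambda_1=1$. We do not prove this. For surfaces the only case left open is $\lambda_1=\lambda_2>1$.

\section{Flows, heights and degrees}
This section collects the tools. Throughout the paper $p$ is an indifferent fixed point of $\varphi$ and $\varphi_s$ is analytically linearizable. This is automatic if $p$ is unipotent. We use the maximum norm on $\C^n$, and $\Delta_r$ is the polydisc $\{|x|<r\}$.

\subsection{Nilpotent flows}
Denote $X=\log\varphi_u$ and $\Phi_t=\exp(tX)$. Choose holomorphic coordinates $x$ centered at $p$ in which $\varphi_s$ is a diagonal unitary matrix $S$. Since $S$ preserves $X$, we have
\begin{equation}
\label{equ:iter}
\varphi^k=S^k\circ\Phi_k=\Phi_k\circ S^k .
\end{equation}
After a linear change inside each eigenspace of $S$, the linear part of $X(x_j)$ involves only the $x_i$ with $i>j$.

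\begin{defi}
Fix numbers $1=\theta_1<\dots<\theta_n<2$ that are linearly independent over ${\mathbb Q}$, and give $x^\alpha$ the weight $\sum\alpha_j\theta_j$. The initial term $\ini(u)$ of a non-zero power series is its monomial $cx^\alpha$ of lowest weight. We put $\ini(u/v)=\ini(u)/\ini(v)$.
\end{defi}

The derivation $X$ raises weights by at least a fixed positive amount. Hence the formula $u\circ\Phi_t=\sum_j t^jX^j(u)/j!$ gives the following lemma, whether or not $X$ converges.

\begin{lem}
\label{lem:ini}
Let $0\neq u\in\C[[x]]$. The coefficients of $u\circ\Phi_t$ are polynomials in $t$ and $\ini(u\circ\Phi_t)=\ini(u)$. If $tX(u)\neq0$ then $\ini(u\circ\Phi_t-u)=t\,\ini(X(u))$.
\end{lem}

\begin{lem}
\label{lem:dom}
Suppose that $X$ is holomorphic near $\overline{\Delta}_{r_0}$ and let $\kappa=3n$. There is $c>0$ such that $\Phi(x,t)=\Phi_t(x)$ is holomorphic on
\[ D=\{(x,t)\in\C^n\times\C:\ |x|<c(1+|t|)^{-\kappa}\} \]
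and $\Phi(D)\subset\Delta_{r_0}$.
\end{lem}
\begin{proof}
The linear part $A$ of $X$ satisfies $\|e^{tA}\|\leq C(1+|t|)^{n-1}$. As long as the trajectory stays in $\Delta_{r_0}$ and $|t|\leq L$, the function $y(t)=e^{-tA}\Phi_t(x)$ satisfies $|y'|\leq C'(1+L)^{3n-3}|y|^2$. Let $|x|<c(1+L)^{-3n}$, with $c$ small and independent of $L$. Integrating along the radii of the disc $|t|\leq L$ we get $|y|\leq2|x|$ and $|\Phi_t(x)|\leq2Cc<r_0$.
\end{proof}

\subsection{Heights}
We use a variant of Cartan's characteristic function, normalized by initial terms. Fix $0<\rho<r$. Let $M_\rho$ be the mean over the torus $|x_1|=\dots=|x_n|=\rho$. For a non-zero meromorphic function $u$ on $\Delta_r$ with $\ini(u)=cx^\alpha$, we put
\[ \ell(u)=\log|c|+(\alpha_1+\dots+\alpha_n)\log\rho . \]
Then $\ell(uv)=\ell(u)+\ell(v)$. If $u$ is holomorphic we have Jensen's inequality
\begin{equation}
\label{equ:jensen}
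\ell(u)\leq M_\rho(\log|u|),
\end{equation}
with equality if $u$ has no zeros. Indeed
$M_\rho(\log|u(e^{\sigma\theta_1}x_1,\dots,e^{\sigma\theta_n}x_n)|)-\sigma\sum\alpha_j\theta_j$
is a convex function of $\sigma\leq0$. It tends to $\ell(u)$ as $\sigma\to-\infty$, so it is non-decreasing.

\begin{defi}
A tuple $F$ of holomorphic functions is reduced if its common zeros have codimension at least $2$. Every non-zero tuple $a$ of meromorphic functions on $\Delta_r$ can be written as $a=uF$, with $u$ meromorphic and $F$ reduced. Its height is
\[ h(a)=M_\rho(\log|F|)+\ell(u). \]
\end{defi}

The factorization exists because divisors on a polydisc are principal. It is unique up to a function without zeros, so $h(a)$ is well defined. We write $a\otimes b$ for the tuple of the products $a_ib_j$.

\begin{lem}
\label{lem:height}
The height has the following properties.
\begin{itemize}
\item[(a)] $h(ua)=\ell(u)+h(a)$ and $h(a\otimes b)=h(a)+h(b)$.
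\item[(b)] $h(a\circ S)=h(a)$.
\item[(c)] $h(a)\leq M_\rho(\log|a|)$ if $a$ is holomorphic.
\item[(d)] If $|b|\leq C|a|$ outside a proper analytic set then $h(b)\leq h(a)+\log C$.
\end{itemize}
\end{lem}
\begin{proof}
Property (a) is immediate. Property (b) holds because $S$ preserves $M_\rho$ and $\ell$, and (c) follows from (\ref{equ:jensen}). For (d) write $a=uF$ and $b=vG$ with $F,G$ reduced. Then $|v/u|\,|G|\leq C|F|$. So $v/u$ is locally bounded outside a set of codimension $2$, and therefore holomorphic. By (\ref{equ:jensen}),
\[ h(b)-h(a)\leq M_\rho\left(\log\frac{|v/u|\,|G|}{|F|}\right)\leq\log C. \qedhere \]
\end{proof}

\subsection{Potential theory}
Let ${\mathcal G}$ be the Green function of $\C\setminus[0,1]$ with pole at infinity. It tends to $0$ at the origin, and ${\mathcal G}(K)=\log(2K-1+2\sqrt{K^2-K})\leq\log4K$ for real $K>1$. We need the following form of the Bernstein-Walsh inequality.

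\begin{lem}
\label{lem:bw}
Let $u$ be subharmonic on $\C$ with $u(t)\leq\kappa\log(1+|t|)+O(1)$. Suppose that $u\leq0$ on $[0,L]$ outside a countable set. Then $u(t)\leq\kappa\,{\mathcal G}(t/L)$ for $t\notin[0,L]$.
\end{lem}

This is the extended maximum principle \cite[Theorem 3.6.9]{Ransford} applied to the difference of the two sides.

We also use a theorem of Kajiwara and Sakai \cite{KS}: {\it every meromorphic function on an arbitrary domain of $\C^m$ is a quotient of two holomorphic functions on that domain.}

\subsection{Dynamical degrees}
Cohomological hyperbolicity enters only through the next lemma. It is a weak form of the inequalities in \cite[Proposition 3.5]{MW} and \cite{Xie}. It holds over any algebraically closed field of characteristic zero. We recall the proof.

\begin{lem}
\label{lem:big}
Let $\varphi$ be cohomologically hyperbolic and let $H$ be big and nef. Denote by $H_j$ the pull-back of $H$ by $\varphi^j$, on a model where the iterates involved are morphisms. Then $H_{2m}+H_0-3H_m$ is big for large $m$.
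\end{lem}
\begin{proof}
Let $\lambda_q$ be the largest dynamical degree. We have $(H_{2m}+H_0)^n\geq\deg_q(\varphi^{2m})$. Siu's inequality in higher codimension \cite{Dang} says that $C(A^i\cdot A'^{\,n-i})A'^{\,i}-(A'^{\,n})A^i$ is pseudo-effective for big and nef $A,A'$, where $C$ depends only on $n$. For $A=H_{2m}$ and $A'=H_m$ it gives
\[ H_{2m}^i\cdot H_m\cdot H_0^{n-1-i}\leq C\deg_i(\varphi^m)\deg_{i+1}(\varphi^m). \]
Since $\lambda_i\lambda_{i+1}<\lambda_q^2$ for all $i$, we get $(H_{2m}+H_0)^n>3n\,(H_{2m}+H_0)^{n-1}\cdot H_m$ for large $m$. This is Siu's criterion for bigness \cite[Theorem 2.2.15]{Laz}.
\end{proof}

\section{Embedding flows}
Until the end of subsection \ref{subsec:growth} we suppose that $X$ converges. Embed $V$ in $\PP^N$ with $p=[1:0:\dots:0]$, and let $z=(1,z_1,\dots,z_N)$ be the tuple of affine coordinates. Choose $r_0$ so small that $X$ is holomorphic near $\overline{\Delta}_{r_0}$ and $|z_j|\leq1$ there. With the notation of lemma \ref{lem:dom} let $r=3^{-\kappa}c$, so that $\Delta_r\times\{|t|<2\}\subset D$. From now on $D$ stands for $D\cap(\Delta_r\times\C)$.

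\subsection{Continuation of the flow}
The results of this subsection hold for every rational map $\varphi$.

\begin{pro}
\label{pro:ext}
The flow $\Phi$ extends to a meromorphic map from $\Delta_r\times\C$ to $V$.
\end{pro}
\begin{proof}
For every integer $k\geq0$ the map
\[ (x,t)\mapsto\varphi^k(S^{-k}\Phi_{t-k}(x)) \]
is meromorphic on $\Delta_r\times\{|t-k|<1\}$. By (\ref{equ:iter}) it agrees with $\Phi$ near $x=0$. Let $D'$ be the union of $D$ and these sets. Each component of each overlap meets $\{x=0\}$, so $\Phi$ is meromorphic on $D'$. The fibers of $D'$ over the $t$-plane are polydiscs. Their radius $R(t)$ is lower semicontinuous, equals $r$ on $[0,\infty)$, and is at least $\min(r,c(1+|t|)^{-\kappa})$.

By the theorem of Kajiwara and Sakai, applied to the functions $z_j\circ\Phi$, it suffices to extend every holomorphic function $G$ on $D'$. Write $G=\sum G_\alpha(t)x^\alpha$, where the $G_\alpha$ are entire. The subharmonic functions $|\alpha|^{-1}\log|G_\alpha|$, with $|\alpha|=\sum\alpha_j\geq1$, are locally uniformly bounded above. Let $u$ be the upper regularization of their upper limit. It is subharmonic or identically $-\infty$, and $u\leq-\log R$ by Cauchy's estimates.

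Apply lemma \ref{lem:bw} to $u+\log r$ and let $L\to\infty$. We obtain $u\leq-\log r$ on $\C$. By Hartogs' lemma the series of $G$ converges locally uniformly on $\Delta_r\times\C$.
\end{proof}

We put $h_k=h(z\circ\varphi^k)$. It depends on $\rho$. By (\ref{equ:iter}) and lemma \ref{lem:height}(b) we also have $h_k=h(z\circ\Phi_k)$. The key estimate is a quantitative version of the last proof.

\begin{pro}
\label{pro:slow}
For every $\gamma>1$ there is $\rho\in(0,r)$ such that $h_k=O(\gamma^k)$.
\end{pro}
\begin{proof}
By proposition \ref{pro:ext} we can write $z\circ\Phi=F/F_0$, where $F=(F_0,\dots,F_N)$ is reduced on $\Delta_r\times\C$. Since $z\circ\Phi$ is holomorphic on $D$, the function $F_0$ has no zeros there. After dividing by $F_0(0,t)$ we have $F(0,t)=(1,0,\dots,0)$. Define
\[ T(s,t)=M_1(\log|F(sx,t)|),\qquad |s|<r,\ t\in\C. \]
This function is plurisubharmonic. It depends on $s$ only through $|s|$, and it is non-decreasing in $|s|$. On $D$ we have $|F|=|F_0|\neq0$. Hence
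\begin{equation}
\label{equ:center}
T(s,t)=0\quad{\rm if}\quad|s|<c(1+|t|)^{-\kappa}.
\end{equation}
Since $\ell(F_0(\cdot,t))=0$, lemma \ref{lem:height} gives
\begin{equation}
\label{equ:hT}
h(z\circ\Phi_t)\leq T(\rho,t).
\end{equation}
Equality holds when $F(\cdot,t)$ is reduced. This is the case for $t$ outside a countable set $E$, because a hypersurface of common zeros in a slice $\Delta_r\times\{t\}$ is a union of irreducible components of $\{F=0\}$.

We first bound $T$ at real times. Represent $\varphi$ by a tuple $P$ of homogeneous polynomials of degree $d\geq2$ that fixes $(1,0,\dots,0)$. Its iterates satisfy $\log|P^k|\leq Cd^k$ on the closed unit polydisc, for some $C>0$. For $t\in[k,k+1]$ the tuple $G=P^k(z\circ S^{-k}\circ\Phi_{t-k})$ is holomorphic on $\Delta_r$. It satisfies $G_0(0)=1$ and $z\circ\Phi_t=G/G_0$. By lemma \ref{lem:height}(c) we get $h(z\circ\Phi_t)\leq Cd^k$ for every $\rho<r$. Thus
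\begin{equation}
\label{equ:real}
T(s,t)\leq Cd^{\,t}\quad{\rm for}\quad|s|<r,\ t\in[0,\infty)\setminus E.
\end{equation}

Fix $L>0$. The open set $\{T<Cd^L+1\}$ is pseudoconvex and has the form $\{|s|<R_L(t)\}$. Therefore $u=\log(r/R_L)$ is subharmonic on $\C$. By (\ref{equ:center}) we have $u\leq\kappa\log(1+|t|)+O(1)$, and by (\ref{equ:real}) it vanishes on $[0,L]\setminus E$. Lemma \ref{lem:bw} gives
\[ R_L(KL)\geq r(4K)^{-\kappa}\quad{\rm for\ all}\ K>1. \]
The right-hand side does not depend on $L$. Choose $K>1$ with $d^{1/K}\leq\gamma$, and then $\rho<r(4K)^{-\kappa}$. Taking $L=k/K$ and using (\ref{equ:hT}) we obtain $h_k\leq T(\rho,k)\leq Cd^{k/K}+1$.
\end{proof}

\subsection{Hyperbolicity as an obstruction}
\label{subsec:growth}
We now bound $h_k$ from below. The next lemma replaces the Northcott property of arithmetic heights.

\begin{lem}
\label{lem:log}
If $X\neq0$ then $h_k\geq\log k-O(1)$ for every $\rho$.
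\end{lem}
\begin{proof}
There is $j$ with $X(z_j)\neq0$. Let $u_k=z_j\circ\Phi_k-z_j$. Lemma \ref{lem:ini} gives $\ell(u_k)=\log k+\ell(X(z_j))$. On the other hand $|u_k|\leq2|z\circ\Phi_k|$ on $\Delta_r$. The height of the tuple $(u_k)$ is $\ell(u_k)$, so $\ell(u_k)\leq h_k+\log2$ by lemma \ref{lem:height}(d).
\end{proof}

\begin{lem}
\label{lem:rec}
Assume the hypothesis of theorem \ref{teo:fam}, where $B$ may be a point. There is $m\geq1$ with the following property. For every $\rho$ there is a constant $C$ such that
\[ h_{k+2m}+h_k\geq3h_{k+m}-C\quad{\it for\ all}\ k\geq0. \]
\end{lem}
\begin{proof}
We can suppose that $B$ is projective. Let $H$ be the section of $V$ by the hyperplane at infinity, and let $m$ be given by lemma \ref{lem:big} for the generic fiber. Take a smooth model $W\to V$ on which $\pi$, $\varphi^m$ and $\varphi^{2m}$ are morphisms.

Some multiple $l(H_{2m}+H_0-3H_m)$ with $l\geq1$ has a non-zero section on the generic fiber. Hence there are a rational function $g\neq0$ on $V$ and an effective very ample divisor $A$ on $B$ such that
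\[ {\rm div}(g)+l(H_{2m}+H_0-3H_m)+\pi^*A\geq0\quad{\rm on}\ W. \]
Let $b$ be the pull-back by $\pi$ of a basis of the rational functions with poles bounded by $A$. If $B$ is a point we take $A=0$ and $b=(1)$. Locally on $W$ the function $|z\circ\varphi^j|^{-1}$, for $j=0,m,2m$, is comparable to the modulus of an equation of $H_j$. The same holds for $|b|^{-1}$ and $\pi^*A$. Since $W$ is compact we obtain
\[ |g|\,|z\circ\varphi^m|^{3l}\leq C'\,|z\circ\varphi^{2m}|^l\,|z|^l\,|b| \]
on a dense Zariski open set.

Compose this inequality with $\varphi^k$ and restrict it to $\Delta_r$. We have $b\circ\varphi^k=b$. We also have $\ell(g\circ\varphi^k)=\ell(g)$, by (\ref{equ:iter}) and lemma \ref{lem:ini}. So lemma \ref{lem:height}(a) and (d) give
\[ \ell(g)+3l\,h_{k+m}\leq l\,h_{k+2m}+l\,h_k+h(b)+\log C'. \qedhere \]
\end{proof}

\begin{proof}[proof of theorems \ref{teo:unip}, \ref{teo:indif} and \ref{teo:fam}]
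Suppose that $X$ converges and $X\neq0$. Let $m$ be given by lemma \ref{lem:rec}. Choose $1<\gamma<2^{1/m}$, and then $\rho$ as in proposition \ref{pro:slow}. With the constant $C$ of lemma \ref{lem:rec}, the numbers $y_j=h_{jm}-C$ satisfy
\[ y_{j+1}\geq3y_j-y_{j-1}. \]
They tend to infinity by lemma \ref{lem:log}, so there is $j_0$ with $y_{j_0}>0$ and $y_{j_0}\geq y_{j_0-1}$. By induction $y_{j+1}\geq2y_j$ for all $j\geq j_0$. This contradicts $h_{jm}=O(\gamma^{jm})$.

Therefore a convergent $X$ vanishes, that is $\varphi_u=Id$. If $p$ is unipotent this means $\varphi=Id$, which the hyperbolicity hypothesis excludes.
\end{proof}

\begin{proof}[proof of corollary \ref{cor:birk}]
The series $\omega_j$ converge because the conjugacy does. In the normalizing coordinates $\varphi_s$ is linear and $\log\varphi_u=\sum\omega_j(x_j\partial/\partial x_j-y_j\partial/\partial y_j)$. This vector field vanishes by theorem \ref{teo:indif}.
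\end{proof}

\subsection{Examples}
The first example applies the theorems. The others show the role of the hypotheses.

{\bf Example.} Let $Q$ be any polynomial map of $\C^n$ that fixes $0$ and has unipotent linear part, and let $d>\deg Q$. The map $Q(x)+(x_1^d,\dots,x_n^d)$ extends to an endomorphism of $\PP^n$ with $\lambda_i=d^i$. Hence its generator diverges. So every unipotent jet has an explicit representative with divergent generator.

{\bf Example.} The map $(x,y)\mapsto(x,(1+x)y)$ has the convergent generator $\log(1+x)\,y\,\partial/\partial y$ at the origin. The map $(u,v,w)\mapsto(u,uv,vw)$ is linear in logarithmic coordinates, so its generator converges at $(1,1,1)$. In both cases all dynamical degrees equal $1$.

{\bf Example.} Siegel discs show that the conclusion of theorem \ref{teo:indif} does occur. The hypothesis on the moduli of the eigenvalues cannot be dropped. At a saddle of an area preserving H\'enon map the Birkhoff normalization converges by a theorem of Moser \cite{Moser56}, and in general the normal form is not linear.

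\begin{rem}
A unipotent germ can also be the exponential of a vector field $Y$ with non-zero eigenvalues in $2\pi i{\mathbb Z}$. This is an instance of the weak resonances studied in \cite{Ribon,Zhang}, and theorem \ref{teo:unip} does not address it. It requires a symmetry. If $\varphi=Id+P+\cdots$ with $P\neq0$ homogeneous of degree at least $2$, then the linear part of $Y$ is semisimple and commutes with the vector field $P$. When $P$ has no such symmetry, theorem \ref{teo:unip} excludes every holomorphic embedding flow.
\end{rem}

\subsection{Birational maps of surfaces}
From now on $V$ is a surface, $\varphi\neq Id$ is birational and $p$ is unipotent. Thus $\Phi_k=\varphi^k$. We do not assume that $X$ converges. By lemma \ref{lem:ini}, a rational identity between functions $u\circ\Phi_t$, their derivatives and $t$ holds for all $t$ as soon as it holds for infinitely many integers. Indeed, after clearing denominators, it says that certain polynomials in $t$ vanish.

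\begin{lem}
\label{lem:eig}
Let $g\neq0$ be a rational function with $g\circ\varphi^k=cg$ for some $k\geq1$ and $c\in\C$. Then $g\circ\varphi=g$.
\end{lem}
\begin{proof}
Comparing initial terms gives $c=1$. So $g\circ\Phi_t=g$ for $t\in k\N$, and hence for all $t$.
\end{proof}

\begin{pro}
\label{pro:int}
If $\varphi$ has a non-constant rational first integral then $X$ converges.
\end{pro}
\begin{proof}
By lemma \ref{lem:eig} the map $\varphi$ has infinite order, and its field $K_0$ of first integrals is algebraically closed in $\C(V)$. So $\varphi$ is an automorphism of infinite order of a geometrically irreducible curve over $K_0$. This curve has genus $0$ or $1$. In both cases some iterate of $\varphi$ preserves a non-zero regular vector field $Y$ on it. We regard $Y$ as a rational vector field on $V$ that annihilates $K_0$. Since $\log\varphi^k=kX$, we can suppose that $\varphi$ preserves $Y$.

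Take a non-constant $g\in K_0$. After subtracting a constant we have $\ini(g)=cx^\alpha$ with $\alpha\neq0$. Choose integers $0<a<b<2a$ with $b/a$ close to $\theta_2$, and let $\sigma(s,y)=(s^a,s^by)$. Then
\[ g\circ\sigma=s^e(cy^{\alpha_2}+O(s)),\qquad e=a\alpha_1+b\alpha_2\neq0. \]
Near each point $(0,y_0)$ the map $\varphi$ lifts to a holomorphic germ $\tilde\varphi=(s+O(s^2),y+O(s))$. Likewise $X$ lifts to a formal vector field $\tilde X=O(s^2)\partial/\partial s+O(s)\partial/\partial y$, and $\tilde X=\log\tilde\varphi$.

Take $y_0$ general. Then $\xi=(g\circ\sigma)^{1/e}$ is $\tilde\varphi$-invariant, and $(\xi,y)$ are coordinates at $(0,y_0)$. The lift of $Y$ is $\xi^jv\,\partial/\partial y$, with $j\in{\mathbb Z}$ and $v$ a unit. Let $\tau=\int_{y_0}^ydy/v$. Since $\tilde\varphi$ preserves $\xi$ and $\partial/\partial\tau$, it has the form $(\xi,\tau+\beta(\xi))$. Hence $\tilde X=\beta(\xi)\partial/\partial\tau$ converges.

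It follows that $X(x_i)\circ\sigma=\sum_ks^kq_k(y)$ converges near $(0,y_0)$. The polynomial $q_k$ has degree at most $k$ and is bounded by $C^{k+1}$ on a fixed disc. So its coefficients are bounded by $C_1^{k+1}$. These are the Taylor coefficients of $X(x_i)$ whose exponents $(i_1,i_2)$ satisfy $ai_1+bi_2=k$. Thus $X$ converges.
\end{proof}

For the converse, the delicate case with $\lambda_1=1$ is that of Riccati difference equations.

\begin{lem}
\label{lem:ric}
Suppose that $X$ converges, that $\C(V)=\C(w,y)$, and that $\varphi(w,y)=(w+1,A(w)y)$ with $A\in PGL_2(\C(w))$. Then $\varphi$ has a non-constant rational first integral.
\end{lem}
\begin{proof}
We first show that $X$ is a rational Riccati vector field. For $t\in\N$ we have $w\circ\Phi_t=w+t$, and the Schwarzian derivative of $y\circ\Phi_t$ with respect to $y$ vanishes. Hence both identities hold for all $t$. Differentiating at $t=0$ we get $X(w)=1$ and $\partial_y^3X(y)=0$. Therefore
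\[ X=\frac{\partial}{\partial w}+(b_0+b_1y+b_2y^2)\frac{\partial}{\partial y}, \]
where the $b_j$ are meromorphic on $\Delta_r$ and $\partial_yb_j=0$. Near a general point of $\Delta_r$, say on the fiber $w=w_0$, we can write $b_j=\beta_j(w)$. For nearby points $x$ of this fiber, the functions $w\mapsto y(\Phi(x,w-w_0))$ solve
\begin{equation}
\label{equ:ric}
y'=\beta_0+\beta_1y+\beta_2y^2 .
\end{equation}
They are meromorphic on $\C$ by proposition \ref{pro:ext}, and they satisfy $y(w+1)=A(w)y(w)$.

Three distinct solutions determine the $\beta_j$, so the $\beta_j$ are meromorphic on $\C$. By analytic continuation $b_j=\beta_j\circ w$ outside the poles of $w$ in $\Delta_r$. The function $w$ does have poles there, since $w\circ\varphi=w+1$ and $\varphi(p)=p$. Restricting to a general disc transverse to its polar curve, we see that $\beta_j$ is meromorphic at infinity. So the $\beta_j$ are rational. Cross-ratios of solutions are constant. Hence every solution of (\ref{equ:ric}) is meromorphic on $\C$ and satisfies $y(w+1)=A(w)y(w)$.

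Next we find two distinct rational solutions, where $y\equiv\infty$ is allowed. Equation (\ref{equ:ric}) is the projectivization of a traceless rational linear system $Z'={\mathcal B}(w)Z$. Its monodromy at infinity is scalar. If infinity is at worst a regular singular point, all solutions of (\ref{equ:ric}) are meromorphic there, and so rational.

Otherwise the system has formal solutions $e^{\pm q(w)}w^{\mu_\pm}\hat Z_\pm$. Here $q$ is a non-constant polynomial in $w^{1/2}$, of degree $\delta$ with respect to $w$, and $\hat Z_\pm$ are non-zero formal series in $w^{-1/2}$. They are the asymptotic expansions of two independent solutions $Z_\pm$ in sectors of opening $3\pi/\delta$, namely the solutions that are recessive in two adjacent sectors of opening $\pi/\delta$ (see \cite{Sibuya}). We have $Z_+(w+1)=\tilde A(w)Z_+(w)$, where $\tilde A$ is a lift of $A$ to $SL_2$ and so has algebraic entries. Hence ${\rm Re}(q(w+1)-q(w))=O(\log|w|)$ in a sector, which forces $\delta\leq1$. The sectors thus have opening larger than $2\pi$. The solutions of (\ref{equ:ric}) defined by $Z_\pm$ then have limits in $\PP^1$ at infinity, so they are rational.

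After a change of $y$ by an element of $PGL_2(\C(w))$, the two rational solutions are $0$ and $\infty$. Then $A$ is multiplication by a rational function. A third solution is meromorphic on $\C$ and has rational logarithmic derivative. So it equals $R(w)e^{Q(w)}$, with $R$ rational and $Q$ a polynomial. The difference equation shows that $e^{Q(w+1)-Q(w)}$ is rational, hence a constant $c$. The function $g=y/R(w)$ satisfies $g\circ\varphi=cg$, and lemma \ref{lem:eig} applies.
\end{proof}

\begin{proof}[proof of theorem \ref{teo:surf}]
One implication is proposition \ref{pro:int}. Suppose that $X$ converges. Since $\lambda_0=\lambda_2=1$, theorem \ref{teo:unip} gives $\lambda_1=1$. By the classification of Gizatullin and Diller-Favre \cite[Theorem 0.2]{DF}, one of the following holds up to birational conjugacy:
\begin{itemize}
\item[(i)] some iterate of $\varphi$ lies in the identity component of the automorphism group;
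\item[(ii)] $\varphi$ preserves a rational fibration;
\item[(iii)] $\varphi$ is an automorphism that preserves an elliptic fibration.
\end{itemize}
By lemma \ref{lem:eig} it suffices to find a first integral for an iterate. Note that a rational map from $V$ to an abelian variety is regular at $p$. So it cannot semiconjugate an iterate of $\varphi$ to a non-trivial translation.

In case (i) some iterate $\varphi^k$ generates a Zariski dense subgroup of a connected commutative algebraic group $\Gamma$. If $\Gamma$ has no open orbit, Rosenlicht's theorem provides a first integral. Otherwise $V$ is birational to $\Gamma$ and $\varphi^k$ is a translation. The group $\C^2$ has no Zariski dense cyclic subgroup. So $\Gamma$ maps onto $\C^*$ or onto an abelian variety of positive dimension, and the image of $\varphi^k$ is non-trivial. This contradicts lemma \ref{lem:eig} or the observation above.

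In cases (ii) and (iii) let $\psi$ be the automorphism induced on the base curve. We are done if $\psi$ has finite order. This holds if the base has positive genus, because then $\psi$ fixes the image of $p$. So suppose that the base is $\PP^1$ and $\psi$ has infinite order. By lemma \ref{lem:eig} it is not diagonalizable, so $\psi(w)=w+1$ in some coordinate.

In case (ii) Tsen's theorem gives $\C(V)=\C(w,y)$, and we apply lemma \ref{lem:ric}. In case (iii) the finitely many critical values of the fibration are permuted by $\psi$, so the fibration is smooth over $\C$. Its period map is constant by Liouville's theorem. A smooth projective isotrivial family of curves is trivialized by a finite unramified cover, and $\C$ is simply connected. Hence $V$ is birational to the product of $\PP^1$ and an elliptic curve. The projection onto that curve is the Albanese map, so it is preserved by $\varphi$. We are back in the case of a base of positive genus.
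\end{proof}

\end{document}
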